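# Edit Distance, LCS and LIS in Polynomial Time and $n^\varepsilon$ Space

Claude

*Autonomous unpublished manuscript*

## Abstract

It has been open whether the edit distance or the longest common subsequence (LCS) of two strings of length $n$ can be computed exactly in polynomial time and $O(n^{1-\delta})$ space for some $\delta>0$. We show that $O(n^\varepsilon)$ bits suffice for every $\varepsilon>0$. The same bound holds for the longest increasing subsequence (LIS), for dynamic time warping, and for evaluating any transposition network. The best previous polynomial-time space bounds were $n^{1-o(1)}$ for edit distance and LCS, and $n^{1/2-o(1)}$ for LIS. We also compute edit distance and LCS in $O(n^{2+2\delta})$ time and $O(n^{1-\delta})$ words, for every $0\le\delta\le 1/3$. All algorithms are deterministic.

## 1. Introduction

We use a word RAM with $\Theta(\log n)$-bit words, read-only random-access input and write-only output. Only working memory counts as space. Symbols and costs are integers of $O(\log n)$ bits, and a cost can be looked up in constant time.

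### Previous results

Dynamic programming finds an optimal alignment of two strings in $O(n^2)$ time and $O(n)$ words [8]. Savitch's method [13] needs only $O(\log^2 n)$ bits, but takes $n^{O(\log n)}$ time. In polynomial time, the following was known.

**Edit distance and LCS.** Cheng, Jin, Li and Zheng [6] raised the question of exact computation in $O(n^{1-\delta})$ space, and gave small-space approximation algorithms. Kiyomi, Horiyama and Otachi [9] gave an exact algorithm using $O(n^3)$ time and $O(n\log^{3/2}n/2^{\sqrt{\log n}})$ bits, and stated the $O(n^{1-\delta})$ question as an open problem. In 2026, Chmel, Dudeja, Koucký, Mertz and Rajgopal [7] matched the frontier $n/2^{\Theta(\sqrt{\log n})}$ using catalytic memory.

**LIS.** Kiyomi, Ono, Otachi, Schweitzer and Tarui [10] achieved $O(\sqrt n\log n)$ bits. In November 2026, Matsumoto and Kiyomi [12] improved this to $\sqrt n/2^{\Omega(\sqrt{\log n})}$ bits, with time $O(n^{2+\varepsilon})$.

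**Layered planar digraphs.** Chakraborty and Tewari [4] decided reachability in $O(n^\varepsilon)$ space. For shortest paths they obtained $n^{1/2+\varepsilon}$ space, on all planar digraphs [5].

### New results

**Theorem 1.** For every fixed $0<\varepsilon<1$, each of the following can be computed exactly and deterministically in $n^{O(1/\varepsilon)}$ time and $O(n^\varepsilon)$ bits.

- **(a)** The LCS, the edit distance with arbitrary symbol-dependent costs, and the dynamic time warping distance of two sequences of length at most $n$, together with an optimal alignment.
- **(b)** A longest increasing subsequence of a sequence of length $n$.
- **(c)** The output, on given inputs, of a transposition network with at most $n$ wires and $n$ stages.
- **(d)** A shortest path between two vertices of a weighted $n$-vertex layered digraph, given with an ordering of each layer under which no two edges cross.

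**Theorem 2.** For every integer $s$ with $n^{2/3}\le s\le n$, the problems in Theorem 1(a) can be solved deterministically in $O(n^4/s^2)$ time and $O(s)$ words.

Either theorem answers the question of [6, 9]. With $s=\lceil n^{2/3}\rceil$, Theorem 2 gives $O(n^{8/3})$ time and $O(n^{2/3}\log n)$ bits. This improves both the time and the space of [9] by polynomial factors.

### Method and credit

We treat the alignment grid as a sequence of stages, each a min-plus matrix whose edges do not cross. Krusche and Tiskin [11] showed that string comparison is also the evaluation of a transposition network, which can be run on 0/1 inputs and processed block by block. Since comparators join only adjacent wires, each network stage acts on prefix counts as a matrix of the same kind. Any group of consecutive stages therefore acts as a Monge matrix.

Cut the grid or network after $m$ chosen stages, and divide each cut into $b$ blocks. A *corridor* chooses one block in every cut. Optimising inside one corridor is a narrower instance of the same problem, but there are $b^m$ corridors. Barnes, Buss, Ruzzo and Schieber [3] search such block sequences recursively, as do the authors of [9]. This costs a factor $b^{O(\log m)}$, which limits their saving to $2^{O(\sqrt{\log n})}$.

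Our new step is Lemma 7. It constructs a chain of only $O(mb)$ corridors that contains an optimal path, and it does so by solving only narrow instances. It can therefore be applied recursively.

The other ingredients are known. Uncrossing of paths and monotonicity of minimisers are classical tools for Monge matrices and alignment graphs [1, 2]. The outer recursion on the number of stages follows [13, 4]. The proofs below are self-contained.

## 2. Networks as products of Monge matrices

Matrices have entries in $\mathbb Z\cup\{\infty\}$, with rows and columns indexed by a finite integer interval $V$ of *positions*. The min-plus product is
$$(A\otimes B)(u,v)=\min_z\,\bigl(A(u,z)+B(z,v)\bigr).$$

A *route* through $A_1,\dots,A_m$ is a vector $x=(x_0,\dots,x_m)\in V^{m+1}$. Its cost is
$$\operatorname{cost}(x)=\sum_{i=1}^m A_i(x_{i-1},x_i).$$
Thus $(A_1\otimes\cdots\otimes A_m)(u,v)$ is the least cost of a route from $u$ to $v$.

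Write $\wedge$ and $\vee$ for minimum and maximum, taken coordinatewise on vectors. A matrix $A$ is *Monge* if, for all $u,u',v,v'$,
$$A(u\wedge u',v\wedge v')+A(u\vee u',v\vee v')\le A(u,v)+A(u',v'). \tag{1}$$

Call $(u,v)$ an *edge* of $A$ if $A(u,v)$ is finite. Edges $(u,v)$ and $(u',v')$ *cross* if $u<u'$ and $v>v'$. A matrix without crossing edges is Monge. Indeed, if the right side of (1) is finite, the two edges are comparable coordinatewise, and (1) is an equality.

A matrix is *local* if every edge $(u,v)$ has $|u-v|\le1$. In a local matrix, a crossing pair must have the form $(u,u+1)$, $(u+1,u)$.

**Lemma 3.** If $A_1,\dots,A_m$ are Monge, then any two routes $x,y$ satisfy
$$\operatorname{cost}(x\wedge y)+\operatorname{cost}(x\vee y)\le\operatorname{cost}(x)+\operatorname{cost}(y). \tag{2}$$
Moreover, $A_1\otimes\cdots\otimes A_m$ is Monge.

*Proof.* Summing (1) over the $m$ steps gives (2). For the second statement, apply (2) to optimal routes from $u$ to $v$ and from $u'$ to $v'$. ∎

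### Transposition networks

A *transposition network* has wires $1,\dots,w$ and a sequence of stages. Each stage is a set of comparators on disjoint pairs of adjacent wires. A comparator on wires $g,g+1$ puts the larger value on wire $g$ and the smaller on wire $g+1$.

For a 0/1 input and $0\le g\le w$, let $h_t(g)$ be the number of ones on wires $1,\dots,g$ after stage $t$. Define a matrix $M_t$ on $V=\{0,\dots,w\}$ as follows.

- If stage $t$ compares wires $g,g+1$, set $M_t(g-1,g)=1$ and $M_t(g+1,g)=0$.
- For every other $g$, set $M_t(g,g)=0$.
- All remaining entries are $\infty$.

**Lemma 4.** Each $M_t$ is local and Monge, and $h_t=h_{t-1}\otimes M_t$.

*Proof.* If stage $t$ does not compare wires $g,g+1$, then $h_t(g)=h_{t-1}(g)$.

Otherwise, let these wires carry bits $z,z'$ before the stage. Wires $g-1,g$ are not compared in this stage, and $\max(z,z')=\min(1,z+z')$. Hence
$$h_t(g)=h_{t-1}(g-1)+\max(z,z')=\min\bigl(h_{t-1}(g-1)+1,\ h_{t-1}(g+1)\bigr).$$

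Locality is immediate. Crossing edges $(g,g+1)$ and $(g+1,g)$ would require two comparators on wire $g+1$ in one stage. ∎

For strings $X,Y$ of lengths $n_1,n_2$, the network of [11] has $n_1+n_2$ wires. Each mismatch $X_i\ne Y_j$ gives a comparator in stage $i+j-1$, on wires $n_1-i+j$ and $n_1-i+j+1$. To treat alignments, we use a grid that has the same layout and allows arbitrary weights in each cell.

The *alignment grid* has vertices $(i,j)$ for $0\le i\le n_1$ and $0\le j\le n_2$. It has weighted edges into $(i,j)$ from $(i-1,j)$, $(i,j-1)$ and $(i-1,j-1)$. Any of these edges may be absent.

**Lemma 5.** Paths in an alignment grid correspond, with the same costs, to finite-cost routes through consecutive members of a sequence of $n_1+n_2$ local Monge matrices on $n_1+n_2+1$ positions. Each matrix entry is computable in constant time from the edge weights.

*Proof.* Put vertex $(i,j)$ in layer $i+j$ at position $n_1-i+j$. Subdivide each diagonal edge by a vertex at the same position in the intermediate layer. Give one half the original weight and the other half weight zero. Every edge now joins consecutive layers and changes the position by at most one. Take the weight matrices between consecutive layers.

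Only original grid vertices are tails of edges that change position. Within a layer, their positions all have the same parity. So the edges $(u,u+1)$ and $(u+1,u)$ cannot both occur, and no edges cross. ∎

## 3. A short chain of corridors

Fix Monge matrices $A_1,\dots,A_m$, where $m\ge1$.

A *box* is a product $B=I_0\times\cdots\times I_m$ of nonempty subintervals of $V$. Its *width* is $\max_i|I_i|$, and its *value* is
$$\operatorname{val}(B)=\min_{x\in B}\operatorname{cost}(x).$$
Shorter boxes $I_0\times\cdots\times I_i$ refer to the matrices $A_1,\dots,A_i$.

Fix a box $B$. Partition each $I_i$ into nonempty consecutive *blocks*
$$I_{i,1}<I_{i,2}<\cdots<I_{i,b_i},\qquad b_i\le b.$$
A *corridor of depth $i$* is a vector $c=(c_0,\dots,c_i)$ with $1\le c_j\le b_j$. Its box is
$$B(c)=I_{0,c_0}\times\cdots\times I_{i,c_i}.$$
Because the blocks are ordered intervals, corridors $c,c'$ of equal depth satisfy
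$$x\in B(c),\ y\in B(c')\quad\Longrightarrow\quad x\wedge y\in B(c\wedge c'),\quad x\vee y\in B(c\vee c'). \tag{3}$$

A *sweep of depth $i$* is a sequence of corridors
$$(1,\dots,1)=c^0\le c^1\le\cdots\le c^R=(b_0,\dots,b_i)$$
in which each step increases exactly one coordinate by one. Thus $R=\sum_{j\le i}(b_j-1)$, and a sweep has at most $(i+1)b$ corridors.

We store a sweep as the list of the $R$ coordinates that are increased. For example, the list $0,1,0$ represents $(1,1),(2,1),(2,2),(3,2)$. This takes $O(mb)$ words. The corridors can be enumerated by updating a single array.

For $v\in I_i$, let $D_i(v)$ be the least cost of a route in $I_0\times\cdots\times I_i$ ending at $v$. Call $v$ *reachable* if $D_i(v)$ is finite. A sweep of depth $i$ is *complete* if, for every reachable $v\in I_i$, some $B(c^r)$ contains a route that ends at $v$ and has cost $D_i(v)$.

For a corridor $c$ of depth $i<m$ and a position $v\in I_{i+1}$, put
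$$F_c(v)=\operatorname{val}\bigl(B(c)\times\{v\}\bigr).$$

**Lemma 6.** Let $c^0,\dots,c^R$ be a complete sweep of depth $i<m$.

1. For every $v\in I_{i+1}$, we have $D_{i+1}(v)=\min_r F_{c^r}(v)$.
2. For reachable $v\in I_{i+1}$, let $a(v)$ be the least $r$ attaining this minimum. Then $a$ is nondecreasing on the reachable positions.

*Proof.* (1) Every $F_{c^r}(v)$ is at least $D_{i+1}(v)$. If $v$ is reachable, take an optimal route to $v$, and let $u\in I_i$ be its penultimate position. By completeness, its prefix can be replaced by an optimal route to $u$ in some $B(c^r)$. This does not increase the cost.

(2) Suppose $v<v'$ are reachable and $r=a(v)>r'=a(v')$. Choose routes
$$x\in B(c^r)\times\{v\},\qquad y\in B(c^{r'})\times\{v'\}$$
of costs $D_{i+1}(v)$ and $D_{i+1}(v')$. Since $c^{r'}\le c^r$, property (3) gives
$$x\wedge y\in B(c^{r'})\times\{v\},\qquad x\vee y\in B(c^r)\times\{v'\}.$$
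By (2),
$$F_{c^{r'}}(v)+F_{c^r}(v')\le D_{i+1}(v)+D_{i+1}(v')<\infty.$$
As $F_{c^r}(v')\ge D_{i+1}(v')$, it follows that $F_{c^{r'}}(v)\le D_{i+1}(v)$. This contradicts the minimality of $a(v)$. ∎

The algorithm makes two kinds of query.

- A *value query* for a corridor $c$ of depth $m$ returns $\operatorname{val}(B(c))$.
- A *probe* takes a corridor $c$ of depth $i<m$. For each block $J$ of $I_{i+1}$, it returns the largest $v\in J$ with $F_c(v)<\infty$, together with $F_c(v)$, or reports that there is no such $v$.

**Lemma 7 (corridor lemma).** One can compute $\operatorname{val}(B)$, and a corridor $c$ of depth $m$ with $\operatorname{val}(B(c))=\operatorname{val}(B)$, using $O(m^2b)$ probes and value queries. Apart from answering them, the algorithm uses $O(m^2b^2)$ time and $O(mb)$ words.

*Proof.* We build complete sweeps of depths $0,1,\dots,m$, keeping only the latest one. The sweep $(1),(2),\dots,(b_0)$ of depth $0$ is complete.

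Suppose $c^0,\dots,c^R$ is a complete sweep of depth $i<m$. Let $J_1,\dots,J_\ell$ be the blocks of $I_{i+1}$. Let $v_\beta$ be the largest reachable position in $J_\beta$, if there is one.

*Step 1: compute the numbers $a(v_\beta)$.* Probe $c^0,\dots,c^R$ in turn. For each block, keep the lexicographically least triple
$$\bigl(-v,\ F_{c^r}(v),\ r\bigr)$$
among the answers for that block. This needs $O(b)$ words.

By Lemma 6(1), block $J_\beta$ receives a triple exactly when $v_\beta$ exists. Every returned position is reachable, so none in $J_\beta$ exceeds $v_\beta$. Hence every $r$ with $F_{c^r}(v_\beta)<\infty$ returns exactly $v_\beta$ for this block. The triple kept is therefore
$$\bigl(-v_\beta,\ D_{i+1}(v_\beta),\ a(v_\beta)\bigr).$$

*Step 2: choose breakpoints.* Set $p_0=0$ and $p_\ell=R$. For $1\le\beta<\ell$, set $p_\beta=a(v_\beta)$ if $v_\beta$ exists, and $p_\beta=p_{\beta-1}$ otherwise. By Lemma 6(2), we have $p_0\le\cdots\le p_\ell$ and
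$$p_{\beta-1}\le a(v)\le p_\beta\qquad\text{for every reachable }v\in J_\beta. \tag{4}$$
For the lower bound, $p_{\beta-1}$ is either $0$ or $a(v')$ for some reachable $v'<v$. For the upper bound, $p_\beta$ is either $R$ or $a(v_\beta)$, and $v\le v_\beta$.

*Step 3: extend the sweep.* For $\beta=1,\dots,\ell$ in order, list the corridors
$$(c^r,\beta),\qquad r=p_{\beta-1},\dots,p_\beta.$$
The list starts at $(c^0,1)$ and ends at $(c^R,\ell)$. Within a group, each step increases one old coordinate by one. Between groups, the step goes from $(c^{p_\beta},\beta)$ to $(c^{p_\beta},\beta+1)$. So the list is a sweep of depth $i+1$.

By (4), it contains $(c^{a(v)},\beta)$ for every reachable $v\in J_\beta$. The box of that corridor contains an optimal route to $v$, so the new sweep is complete.

To obtain its stored form, insert the symbol $i+1$ after the first $p_\beta$ symbols of the old list, for each $1\le\beta<\ell$. This takes $O(mb)$ time and space.

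Finally, make a value query for every corridor in the sweep of depth $m$, and return the best. Completeness shows that its value is $\operatorname{val}(B)$.

There are $m+1$ sweeps, each with at most $(m+1)b$ corridors. Each corridor causes one query and $O(b)$ other work. ∎

## 4. Proof of Theorem 1

We first prove a general statement about Monge matrices.

**Theorem 8.** Let $M_1,\dots,M_L$ be Monge matrices on $V$, where $L,|V|\le N$ and finite entries have $O(\log N)$ bits. Let $2\le k\le N$ and $d\ge1$ be integers with $k^d\ge N$. Any entry of $M_1\otimes\cdots\otimes M_L$ can be computed with $O(d^2k^2)$ words and
$$O\bigl(k^d\,(Ck^4\log N)^{d^2}\bigr)$$
operations and entry lookups, where $C$ is an absolute constant.

*Proof.* We use two nested recursions.

*Recursion on width.* Let $A_1,\dots,A_m$ be Monge, with $m\le k$, and suppose an entry of any $A_i$ can be obtained in time $\tau\ge1$. We compute the value of a box of width at most $k^j$, over any prefix of these matrices, by induction on $j$.

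If $j=0$, the box contains a single route. Add its at most $k$ entries.

If $j\ge1$, split each interval into at most $k$ blocks of size at most $k^{j-1}$, and apply Lemma 7 with $b=k$. A value query is one recursive call on a box of width at most $k^{j-1}$.

To answer a probe of $c$, treat each block $J$ of the next layer separately. For a subinterval $J'\subseteq J$,
$$\operatorname{val}(B(c)\times J')<\infty\quad\Longleftrightarrow\quad F_c(v)<\infty\text{ for some }v\in J'.$$
Binary search over the suffixes $J'$ of $J$ therefore finds the largest $v\in J$ with $F_c(v)$ finite, or shows that there is none. One more call, with $J'=\{v\}$, gives $F_c(v)$. All these boxes have width at most $k^{j-1}$.

Lemma 7 makes $O(k^3)$ queries, and each needs $O(k\log N)$ recursive calls. Writing down the box for a call takes $O(k)$ time. The running time $T_j$ thus satisfies
$$T_0=O(k\tau),\qquad T_j\le O(k^4\log N)\,(T_{j-1}+k).$$
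Every box has width at most $k^d$. So, for an absolute constant $C$, any box can be set up and evaluated in time at most
$$k\,(Ck^4\log N)^d\,\tau. \tag{5}$$
The recursion holds at most $d+1$ frames of $O(k^2)$ words each, in addition to the space for one entry computation.

*Recursion on length.* By induction on $e$, we compute entry $(u,v)$ of any product of at most $k^e$ consecutive matrices $M_t$. For $e=0$ this is a lookup.

For $e\ge1$, split the factors into $m\le k$ consecutive groups, each with at most $k^{e-1}$ factors. Let $A_i$ be the product of group $i$. It is Monge by Lemma 3. The required entry is the value of the box
$$\{u\}\times V\times\cdots\times V\times\{v\}$$
over $A_1,\dots,A_m$. Evaluate it by the recursion on width. The matrices $A_i$ are never stored. Whenever an entry is needed, compute it by a call with parameter $e-1$.

By (5), each of the $d$ levels multiplies the time by at most $k(Ck^4\log N)^d$. Each level adds $O(dk^2)$ words. Every finite cost that is stored is a sum of at most $N$ input entries, so it fits in $O(1)$ words. ∎

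For fixed $d$ and $k=\lceil N^{1/d}\rceil$, Theorem 8 gives
$$O\bigl(N^{4d+1}\log^{d^2}N\bigr)\text{ time}\qquad\text{and}\qquad O(N^{2/d})\text{ words}.$$
Taking $d=\lceil3/\varepsilon\rceil$ gives $N^{O(1/\varepsilon)}$ time and $O(N^\varepsilon)$ bits. These last bounds also hold if each lookup takes a fixed polynomial time and $O(1)$ words.

An optimal route from $u$ to $v$ can be output within the same bounds. Start with $x_0=u$. For $t=1,\dots,L-1$, output a position $x_t=z$ minimising
$$M_t(x_{t-1},z)+(M_{t+1}\otimes\cdots\otimes M_L)(z,v),$$
and finish with $x_L=v$. This uses $O(N^2)$ entry computations and $O(1)$ further words.

We now deduce the four parts of Theorem 1. In each case $N=O(n)$.

**(a)** Each problem is a shortest path problem in an alignment grid, so Lemma 5 applies.

- For edit distance, the three edges into $(i,j)$ carry the costs of deleting $X_i$, inserting $Y_j$, and replacing $X_i$ by $Y_j$.
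- For LCS, horizontal and vertical edges cost $0$. The diagonal edge into $(i,j)$ is present, with cost $-1$, exactly when $X_i=Y_j$. The LCS length is the negated distance from $(0,0)$ to $(n_1,n_2)$.
- For dynamic time warping, every edge into $(i,j)$ with $i,j\ge1$ costs the distance between $X_i$ and $Y_j$. Take a shortest path from $(1,1)$ to $(n_1,n_2)$, and add the distance between $X_1$ and $Y_1$.

In each case an optimal route gives an optimal alignment, in order.

**(b)** Let $Y$ list the distinct values of $X$ in increasing order. The common subsequences of $X$ and $Y$ are exactly the strictly increasing subsequences of $X$. We do not store $Y$. Its $j$th symbol is found in $O(n^2)$ time and $O(1)$ words by $j$ scans of $X$, each finding the next larger value. Now apply (a).

**(c)** For a threshold $\theta$, replace each input $z$ by $1$ if $z\ge\theta$, and by $0$ otherwise. This replacement commutes with every comparator, which is the classical zero-one principle. If the network has $L$ stages, Lemma 4 gives
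$$h_L(g)=\min_u\,\bigl(h_0(u)+(M_1\otimes\cdots\otimes M_L)(u,g)\bigr).$$
Here $h_0(u)$ is obtained by counting, and the matrix entry by Theorem 8. The original output on wire $g$ is the largest input value $\theta$ for which $h_L(g)-h_L(g-1)=1$. Try every input value for every wire.

In particular, run the network of [11] on distinct inputs sorted against the direction of its comparators. This outputs the seaweed permutation, which encodes all semi-local LCS scores of the two strings.

**(d)** Number the vertices of each layer in the given order. The weight matrices between consecutive layers, padded with $\infty$, have no crossing edges. They are therefore Monge, and Theorem 8 applies. ∎

## 5. Proof of Theorem 2

For local matrices, one application of Lemma 7 suffices, because its queries can be answered by ordinary dynamic programming.

By Lemma 5 and the reductions above, we must find an optimal route from $u$ to $v$ through local Monge matrices $M_1,\dots,M_L$, where $L,|V|=O(n)$. Put $q=\lceil n/s\rceil$.

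Split the matrices into $m=O(q)$ consecutive groups of at most $s$ matrices, with products $A_1,\dots,A_m$. Take the box $\{u\}\times V\times\cdots\times V\times\{v\}$. Split each of its intervals into at most $b=O(q)$ blocks of size at most $s$.

*Propagation.* Let $f$ be a vector that is infinite outside one block. By locality, its products with successive matrices of one group are infinite outside a window of at most $3s$ positions. Each new entry is a minimum of at most three terms. So $f\otimes A_i$ can be computed in $O(s^2)$ time and $O(s)$ words.

*Queries.* Let $c$ be a corridor of depth $i$. Start with the vector that is $0$ at $u$ and infinite elsewhere. For $j=1,\dots,i$, multiply by $A_j$ and then replace all entries outside $I_{j,c_j}$ by $\infty$. By induction on $j$, the resulting vector $f_c$ gives the least cost of a route in $B(c)$ to each endpoint.

If $i=m$, the minimum of $f_c$ answers the value query. If $i<m$, then $F_c$ is the restriction of $f_c\otimes A_{i+1}$ to $I_{i+1}$, and one scan of its window answers the probe. Each query takes $O(qs^2)$ time and $O(s+q)$ words.

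*Total cost.* Lemma 7 makes $O(q^3)$ queries and does $O(q^4)$ other work. The time is
$$O(q^4s^2)=O(n^4/s^2).$$
The space is $O(s+q^2)$ words. This is $O(s)$, because $s\ge n^{2/3}$.

*Output of an alignment.* Lemma 7 also returns an optimal corridor $c$. Set $x_m=v$. For $i=m-1,\dots,0$, recompute $f_{(c_0,\dots,c_i)}$, and compute the column $A_{i+1}(\cdot,x_{i+1})$ by backward propagation. Choose $x_i$ to minimise their sum. This finds an optimal route through $A_1,\dots,A_m$ in $O(q^2s^2)$ time, and the route occupies $O(q)$ words.

Expand its steps in order by Hirschberg's method [8]. To connect two given vertices $h\le s$ layers apart, propagate forwards and backwards to find an optimal vertex in the middle layer. This takes $O(h^2)$ time and $O(h)$ words. Discard the vectors and recurse on the two halves. Each group costs $O(s^2)$ time and $O(s)$ words in total, which is within the stated bounds. ∎

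## 6. What remains open

The exponent of the running time in Theorem 1 grows as $\varepsilon$ decreases. For LIS, our improvement over [12] is in space, and our polynomial running time is larger than theirs.

We do not show that these problems can be solved simultaneously in polynomial time and polylogarithmic space. Theorem 8 with $k=\lceil\log N\rceil$ gives $O(\log^5 n)$ bits and $n^{O(\log n/\log\log n)}$ time. Reaching polynomial time in that space for general Monge products would also improve the reachability bound of [4].
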